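\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\SB}{\mathsf{SB}}
\newcommand{\Vev}{\mathsf{Vect}^{\mathrm{ev}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\sY}{\mathscr{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\check{\mathfrak{h}}}
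\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Isoc}{\mathrm{Isoc}}
\newcommand{\Loc}{\mathrm{Loc}^{\mathrm{unip}}}
\newcommand{\Shvu}{\mathrm{Shv}^{\mathrm{unip}}}
\newcommand{\Waff}{W_{\mathrm{aff}}}
\newcommand{\Zent}{\mathrm{Z}}
\newcommand{\isoto}{\xrightarrow{\ \sim\ }}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Perv}{Perv}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ch}{Ch}
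\DeclareMathOperator{\Ad}{Ad}

\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}

\title[Unipotent categorical local Langlands for all groups]{The unipotent categorical local Langlands correspondence for all reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the unipotent part of the categorical local Langlands conjecture, with $\overline{\mathbb Q}_\ell$-coefficients, for every connected reductive group over every non-archimedean local field. The group may be wildly ramified and need not be quasi-split. The unramified case is due to Zhu. The main step is to show that the affine Hecke category, as a monoidal $\infty$-category with its Frobenius automorphism, is determined by the Iwahori--Weyl group with its Frobenius action and by the size of the residue field. This gives a Frobenius equivariant form of Bezrukavnikov's equivalence for all groups. We also show that the nearby cycles central functor factors through representations of the inertia invariants of the dual group, which answers a question of \c{C}ilo\u{g}lu.
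\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Several categories of sheaves on the loop group of a reductive group $G$ can be described by the Langlands dual group $\check G$. For split groups, the basic examples are the geometric Satake equivalence and, at Iwahori level, the equivalences of Arkhipov--Bezrukavnikov \cite{AB} and Bezrukavnikov \cite{Bez}. For ramified groups, $\check G$ has to be replaced by the fixed points $\check G^I$ of the inertia group, which may be disconnected. This was established for the Satake equivalence in \cite{ZhuSat,Ri}. It was established by \c{C}ilo\u{g}lu \cite{Cil} for the Arkhipov--Bezrukavnikov equivalence of a tamely ramified group over a Laurent series field.

A principal arithmetic aim of this theory is the categorical local Langlands conjecture \cite{FS,Hel,Zhu}. It predicts that a category glued from representations of $p$-adic groups is equivalent to coherent sheaves on the stack of Langlands parameters. Ben-Zvi--Chen--Helm--Nadler \cite{BCHN} embedded the Iwahori block of a split group into such sheaves. Zhu \cite{Zhu} proved the tame part of the equivalence for unramified groups. For ramified groups, Solleveld \cite{Sol} parametrized the irreducible unipotent representations, and the embeddings of generic Bernstein blocks constructed by Helm--Solleveld--Xu \cite{HSX} apply to many quasi-split groups. The purpose of this paper is to prove the unipotent part of the equivalence with no hypothesis on the group or on the field.

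\subsection{Main result}
Let $F$ be a non-archimedean local field with residue field $\mathbb F_q$ of characteristic $p$. Let $I$ be its inertia group and $\sigma$ an arithmetic Frobenius. Fix a prime $\ell\neq p$ and put $\Lambda=\overline{\mathbb Q}_\ell$. Let $G$ be a connected reductive group over $F$.

On the constructible side is the stack $\Isoc_G=LG/\Ad_\sigma LG$ of $G$-isocrystals, with the sheaf theory of \cite{Zhu}. It has strata $i_b\colon\Isoc_{G,b}\to\Isoc_G$ indexed by the Kottwitz set $B(G)$. Sheaves on the stratum $b$ are complexes of smooth representations of the $\sigma$-centralizer $G_b(F)$, and $G_1=G$. Let $\Shvu(\Isoc_G)$ be the category of sheaves whose $!$-restriction to each stratum has cohomology that is unipotent in the sense of Lusztig.

On the coherent side is the stack
\[
\Loc_G=\cL/\check G^I,\qquad
\cL=\{(g,N)\in\check G^I\times\operatorname{Lie}\check G^I \mid \Ad(g)\sigma(N)=qN\}.
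\]
This is the open and closed substack of Weil--Deligne parameters $(r,N)$ for which $r|_I$ is conjugate to $i\mapsto 1\rtimes i$. The element $g$ is given by $r(\sigma)=g\rtimes\sigma$.

For groups that are not quasi-split we need a twist. Let $\check G_{\mathrm{sc}}$ be the simply connected cover of the derived group of $\check G$. There is an exact sequence
\begin{equation}\label{eq:cover}
1\to Z(\check G_{\mathrm{sc}})^I\to\widetilde H:=\check G_{\mathrm{sc}}^I\times Z(\check G)^I\to\check G^I\to1 .
\end{equation}
An inner twist defining $G$ gives a character $\omega$ of the kernel, which we take to be trivial if $G$ is quasi-split; see \S\ref{ss:dual}. Let $\IndCoh(\Loc_G)_\omega$ be the summand of $\IndCoh(\cL/\widetilde H)$ on which the kernel acts by $\omega$. For trivial $\omega$ this is $\IndCoh(\Loc_G)$. Compare \cite{DE} for the treatment of general inner forms on the Fargues--Fontaine curve.

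Finally, let $\cI$ be an Iwahori model of $G$, and let $\sH_G$ be the category of constructible complexes on its Hecke stack $\Hk$. It comes with the central functor $\Zent\colon\Rep(\check G)\to\sH_G$, defined by nearby cycles, and with the affine Deligne--Lusztig induction $\Ch\colon\sH_G\to\Shvu(\Isoc_G)$.

\begin{thrm}\label{thm:main}
For every connected reductive group $G$ over $F$ there is an equivalence of $\Lambda$-linear stable $\infty$-categories
\[
\LL_G\colon\Shvu(\Isoc_G)\isoto\IndCoh(\Loc_G)_\omega
\]
with the following properties.
\begin{enumerate}
\item For $V\in\Rep(\check G)$ and $\cF\in\sH_G$, we have
\[
\LL_G\Ch(\Zent(V)\star\cF)\cong V\otimes\LL_G\Ch(\cF).
\]
\item If $G$ is quasi-split, then $\LL_G$ sends $i_{1*}\cInd_{\cI(O_F)}^{G(F)}\Lambda$ to the coherent Springer sheaf, that is, to the direct image of the structure sheaf of the derived stack of unipotent parameters with values in a Borel subgroup.
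\end{enumerate}
\end{thrm}

\begin{cor}\label{cor:embed}
For every $b\in B(G)$, the derived category of unipotent representations of $G_b(F)$ embeds fully faithfully into $\IndCoh(\Loc_G)_\omega$. If $G$ is quasi-split, the derived endomorphism algebra of the coherent Springer sheaf is the Iwahori--Hecke algebra of $G(F)$.
\end{cor}

The second assertion overlaps with \cite{BCHN,Zhu,HSX}. We do not treat the non-unipotent tame blocks. We also do not verify the Whittaker normalization of $\LL_G$, or compare it with the spectral action of \cite{FS}.

\subsection{Strategy of the proof}
As in \cite{Zhu}, the functor $\LL_G$ is the trace of Frobenius on a monoidal equivalence for $\sH_G$. The usual construction of such an equivalence starts from a central functor defined on $\Rep(\check G^I)$. For ramified groups, nearby cycles provide no such functor. The substitute found in \cite{Cil} takes values in a module over $\sH_G$. It relies on loop rotation, which is not available for wildly ramified groups or in mixed characteristic.

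We reverse the order, and obtain the central functor at the end. The \emph{Weyl datum} of $G$ is its Iwahori--Weyl group over the completed maximal unramified extension $\breve F$, together with the simple reflections, the elements of length zero, the translations and the action of $\sigma$. Let $\varphi$ be the Frobenius automorphism of $\sH_G$.

\begin{thrm}\label{thm:transfer}
Let $G$ and $G'$ be connected reductive groups over local fields with residue field $\mathbb F_q$. An isomorphism between their Weyl data induces a $\varphi$-equivariant equivalence of monoidal $\infty$-categories $\sH_G\simeq\sH_{G'}$, which matches standard and costandard objects.
\end{thrm}

The proof has two steps.
\begin{itemize}
\item[Step 1:] Equivariant cohomology identifies the even complexes in $\sH_G$ with a category of bimodules in the sense of Abe \cite{Abe}. Without loop rotation, the Iwahori--Weyl group does not act faithfully on the equivariant parameters. Localization at torus fixed points retains the missing information.
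\item[Step 2:] Frobenius has no invariants on the nonzero-degree $\Ext$ groups between suitable Frobenius equivariant even complexes. These objects therefore form an ordinary category, from which we reconstruct the monoidal $\infty$-category $\sH_G$ together with $\varphi$.
\end{itemize}
The Weyl datum of a general group need not come from an unramified group, because its translation group may have torsion. However, up to an inner twist of $\sigma$, it embeds into the product of an unramified datum and a finite abelian group. This leads to the following extension of \cite{Bez}. The notation is explained in \S\ref{ss:steinberg}.

\begin{thrm}\label{thm:bez}
For every $G$ there is an equivalence of monoidal $\infty$-categories
\[
\BB_G\colon\sH_G\isoto\Coh(\St_{\check G^I}),
\]
sending the Wakimoto sheaf $J_\lambda$ to $\cO_\Delta(\lambda)$. If $G$ is quasi-split, it intertwines $\varphi$ with direct image along the automorphism induced by $N\mapsto q^{-1}\sigma(N)$.
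\end{thrm}

Descriptions of Hecke categories by bimodules go back to Soergel, and to \cite{BY} in the affine case. For twisted loop groups in equal characteristic, such a description is given in \cite{DLYZ} by means of Whittaker models. Equal and mixed characteristic are compared geometrically in \cite{Ban} for split groups and in \cite{BC} for tamely ramified groups. Passing to an unramified group with the same combinatorics is the method of \cite{Sol} at the level of Hecke algebras. The principle that purity implies formality is due to Deligne; our use of it is close to \cite{CH,HL}.

Theorem~\ref{thm:main} rests on three substantial results of others. They are Bezrukavnikov's equivalence for unramified groups in equal characteristic, and the computations of the constructible and coherent traces. We state them as Theorems~\ref{thm:unram}, \ref{thm:zhu} and~\ref{thm:bnp}.

\subsection{Other results}
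Question~1.2 of \cite{Cil} asks whether the central functor factors through $\Rep(\check G^I)$. It is noted there that the answer was known for tori and for $\mathrm{SU}_3$. We answer it for all groups, in both equal and mixed characteristic.

\begin{thrm}\label{thm:central}
There is a monoidal functor $\Zent^I\colon\Rep(\check G^I)\to\sH_G$ with values in perverse sheaves, and an isomorphism of functors $\Zent\cong\Zent^I\circ\Res$.
\end{thrm}

We do not claim that this isomorphism is monoidal.

Theorem~\ref{thm:transfer} also shows that $\Shvu(\Isoc_G)$ depends only on $q$ and the Weyl datum. For example, it is the same for a ramified $\mathrm{SU}_{2n+1}$ over $\mathbb Q_2$ and for $\mathrm{Sp}_{2n}$ over $\mathbb F_2(\!(t)\!)$.

\subsection{Contents}
Section~\ref{sec:flags} collects the geometry that we need. Sections~\ref{sec:bim} and~\ref{sec:formal} carry out the two steps above. In Section~\ref{sec:coherent} we pass to the coherent side and prove Theorem~\ref{thm:bez}. Section~\ref{sec:central} treats the central functor, and Section~\ref{sec:proof} proves Theorem~\ref{thm:main}.

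\section{Twisted affine flag varieties}\label{sec:flags}

Put $k=\overline{\mathbb F}_q$. Schemes over $k$ are replaced by their perfections, and in mixed characteristic loop groups are formed with Witt vectors. Stable categories are $\Lambda$-linear $\infty$-categories, and $h\sA$ denotes the homotopy category of $\sA$.

\subsection{Loop groups and the Hecke category}\label{ss:loop}
Choose a maximal $\breve F$-split torus $S$, defined over $F$, and a $\sigma$-stable alcove in its apartment. Let $T$ be the centralizer of $S$ and let $\cI$ be the Iwahori model of the alcove. Put
\[
\Iw=L^+\cI,\qquad \Fl=LG/\Iw,\qquad \Hk=\Iw\backslash\Fl .
\]
The flag variety $\Fl$ is ind-projective \cite{Ri,BS}. The Iwahori--Weyl group is $W=\Waff\rtimes\Omega$, where $\Waff$ is a Coxeter group with simple reflections $\mathbb S$ and $\Omega$ consists of the elements of length zero. The translation subgroup is $X=X_*(T)_I$. We use the following facts from Bruhat--Tits theory, which hold for all $G$; see \cite{KP}, \cite[\S2]{Cil} and \cite[\S2]{ALWY}.
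\begin{enumerate}
\item The $\Iw$-orbits $j_w\colon\Fl_w\to\Fl$ are indexed by $w\in W$. They are affine spaces of dimension $\ell(w)$, with connected stabilizers. If $\ell(vw)=\ell(v)+\ell(w)$, multiplication gives $\Iw v\Iw\times^{\Iw}\Fl_w\cong\Fl_{vw}$.
\item The group $\Iw$ is the semidirect product of a pro-unipotent group and the torus $\sS$ of constant (Teichm\"uller) loops in $S$. We have $X_*(\sS)_{\mathbb Q}=X_{\mathbb Q}$, compatibly with $W$ and $\sigma$.
\item For $s\in\mathbb S$, the parahoric subgroup $P_s\subset LG$ has a reductive quotient of semisimple rank one, with maximal torus $\sS$ and Weyl group $\{e,s\}$. Its flag variety is $P_s/\Iw\cong\mathbb P^1$.
\end{enumerate}

The category $\sH_G=D^b_c(\Hk,\Lambda)$ is monoidal under the convolution product $\star$. It contains the standard and costandard objects $\Delta_w=j_{w!}\Lambda[\ell(w)]$ and $\nabla_w=j_{w*}\Lambda[\ell(w)]$. For $x\in\Omega$ we write $\delta_x=\Delta_x$. Each of the two families is multiplicative when lengths add, and $\nabla_{w^{-1}}$ is inverse to $\Delta_w$. Choose a Borel subgroup of $G_{\breve F}$ containing $T$, whose dominant chamber at a special vertex contains our alcove. The Wakimoto sheaves are the perverse sheaves $J_{\lambda-\mu}=\nabla_{t^\lambda}\star\Delta_{t^{-\mu}}$, for dominant $\lambda,\mu\in X$.

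The $k$-linear $q$-Frobenius $\Fr$ is an automorphism of $\Hk$, and $\varphi=\Fr_*$ is a monoidal automorphism of $\sH_G$.

\subsection{Weyl data}
The Weyl datum of $G$ is the tuple $\mathbf W=(W,\mathbb S,\Omega,X,\sigma)$. The automorphism $\sigma$ of $W$ has finite order. Put
\[
\fa=\Hom(X,\Lambda),\qquad R=\Sym\fa,\qquad \K=\operatorname{Frac}R,
\]
with $\fa$ in degree $2$. The groups $W$ and $\langle\sigma\rangle$ act on $R$. Let $\tau$ be the automorphism of $R$ that restricts to $q^{-1}\sigma$ on $\fa$.

By (2), we have $R=H^*(B\Iw)=H^*(B\sS)$. The morphism $\Fr$ acts on $X_*(\sS)$ by $q\sigma$. Hence
\begin{equation}\label{eq:frobR}
\Fr^*=\tau^{-1}\quad\text{on }R .
\end{equation}

\subsection{Even sheaves}
For $s\in\mathbb S$, let $\cB_s$ be the constant sheaf on $P_s/\Iw$, placed in degree $0$. The \emph{Bott--Samelson sheaves} are the products $\delta_x\star\cB_{s_1}\star\dots\star\cB_{s_n}$. Let $\sE\subset\sH_G$ be the full subcategory obtained from them by taking even shifts, finite sums and summands. It is stable under $\varphi$. It is also stable under convolution, because $\delta_x\star\cB_s\cong\cB_{xsx^{-1}}\star\delta_x$.

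\begin{lem}\label{lem:even}
\begin{enumerate}
\item The subcategory $\sE$ generates $\sH_G$ under shifts, cones and summands. Its objects are dualizable, with duals in $\sE$.
\item For $\cE\in\sE$, the complexes $j_w^*\cE$ and $j_w^!\cE$ are sums of even shifts of the constant sheaf.
\item For $\cE\in\sE$ and a locally closed finite union of orbits $U$, the $R$-module $H^*_{\sS}(U,\cE)$ is even and free of finite rank.
\item There are no odd $\Ext$ groups between objects of $\sE$.
\end{enumerate}
\end{lem}

\begin{proof}
The Bott--Samelson sheaf of a reduced expression for $w$ is supported on $\overline{\Fl_w}$, and is constant of rank one on $\Fl_w$. Generation follows by induction on the support. Let $\pi_s\colon\Fl\to LG/P_s$ be the projection, which is a $\mathbb P^1$-bundle. Then $\cF\star\cB_s=\pi_s^*\pi_{s*}\cF$. This functor has $\pi_s^*\pi_{s*}[2]$ as left and right adjoint, compatibly with left convolution. So $\cB_s[2]$ is dual to $\cB_s$, and (1) follows.

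The orbits cut each fibre of $\pi_s$ into a point and an affine line. Hence $\pi_s^*\pi_{s*}$ preserves the vanishing of odd cohomology sheaves. It also commutes with Verdier duality up to an even shift. So $j_w^*\cE$ and $j_w^!\cE$ have only even cohomology sheaves. These are constant, and the complexes split because the equivariant cohomology $R$ of an orbit is even. This proves (2).

For (3), filter $U$ by closed unions of orbits. The graded pieces $H^*_{\sS}(\Fl_w,j_w^!\cE)$ are even and free, so the long exact sequences break into short ones. For (4), use (1) to assume that the source is $\delta_e$, and apply (2).
\end{proof}

\subsection{Localization}
We include a proof of the localization theorem that applies directly to perfect schemes.

\begin{lem}\label{lem:loc}
The fixed points of $\sS$ on $\Fl$ are the points $w\in W$. Let $Y$ be an $\sS$-stable locally closed quasi-compact subscheme of $\Fl$ or $\Fl\times\Fl$, and let $\cF$ be an equivariant constructible complex on $Y$. Then restriction is an isomorphism
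\[
\K\otimes_RH^*_{\sS}(Y,\cF)\isoto\bigoplus_{y\in Y^{\sS}}\K\otimes_RH^*_{\sS}(\cF_y).
\]
\end{lem}

\begin{proof}
Call an $\sS$-scheme \emph{moving} if it has a map to $\mathbb G_m$ that is equivariant for some nontrivial character $a$ of $\sS$. Such a scheme has no fixed points, and the class of $a$ vanishes in its equivariant cohomology. Thus $a$ acts by zero on every equivariant complex on it, and on any extension by zero of such a complex.

We claim that $\Fl_w\smallsetminus\{w\}$ has a finite filtration by closed subsets whose successive differences are moving. Write $w=sv$ with $\ell(v)<\ell(w)$. By \S\ref{ss:loop}, there is an equivariant map $\Fl_w\to\Fl_s\cong\mathbb A^1$, and $\sS$ acts on the target by a nontrivial character. The preimage of $\mathbb G_m$ is moving. The fibre over $0$ is $\dot s\Fl_v$, and the claim follows by induction.

Consequently $Y\smallsetminus Y^{\sS}$ has such a filtration, in both cases of the lemma. The extension by zero of $\cF$ from this open set therefore has $R$-torsion cohomology.
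\end{proof}

\section{Cohomology and bimodules}\label{sec:bim}

\subsection{The bimodule category}
The following definition is that of \cite{Abe}, with $W$ in place of a Coxeter group. We need none of the theorems of that paper.

Consider evenly graded $R$-bimodules $M$ that are free of finite rank as left modules, equipped with a decomposition into $\K$-subspaces
\[
\K\otimes_RM=\bigoplus_{w\in W}M^w,\qquad mr=w(r)m\quad(m\in M^w,\ r\in R).
\]
Morphisms are bimodule maps of degree zero that respect the decompositions. The tensor product is $M\otimes_RN$, with
\[
(M\otimes_RN)^w=\bigoplus_{uv=w}M^u\otimes_{\K}N^v.
\]

For $x\in\Omega$, let $R_x$ be the left module $R$, placed in the component $x$. For $s\in\mathbb S$, let $B_s=R\otimes_{R^s}R$, decomposed into components $e$ and $s$ by the map $r\otimes r'\mapsto(rr',rs(r'))$. Let $\SB=\SB(\mathbf W)$ be the full monoidal subcategory generated by these objects under even shifts, finite sums and summands. It is an algebra over the symmetric monoidal category $\Vev$ of finite dimensional evenly graded vector spaces. The same is true of $h\sE$.

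Define $\tau M$ to be the graded vector space $M$, with both actions of $R$ precomposed with $\tau^{-1}$, and with $(\tau M)^{\sigma(w)}=M^w$. This gives a monoidal automorphism $\tau$ of $\SB$.

\subsection{The cohomology functor}
For $\cF\in\sH_G$, put $\HH(\cF)=H^*(\Hk,\cF)=H^*_{\sS}(\Fl,\cF)$. The two projections $l,r\colon\Hk\to B\Iw$ make it an $R$-bimodule. Lemma~\ref{lem:loc} gives a decomposition with
\[
\HH(\cF)^w=\K\otimes_RH^*_{\sS}(\cF_w).
\]
The stabilizer $\sS$ of the point $w$ maps to $\Iw\times\Iw$ by $t\mapsto(t,w^{-1}tw)$. So the right action on this summand is the left action twisted by $w$, as required. By Lemma~\ref{lem:even}, $\HH(\cF)$ is even and left free if $\cF\in\sE$.

\begin{thrm}\label{thm:bim}
The functor $\HH$ is a monoidal equivalence $h\sE\isoto\SB$. It is compatible with the action of $\Vev$ and intertwines $\varphi$ with $\tau$.
\end{thrm}

\begin{proof}
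\emph{Monoidality.} Exterior product on $\Hk\times_{B\Iw}\Hk$ gives associative and unital maps
\begin{equation}\label{eq:kunneth}
\HH(\cF)\otimes_R\HH(\cG)\to\HH(\cF\star\cG).
\end{equation}
By proper base change, the target is the cohomology of $\cF\otimes r^*l_*\cG$. Let $\cF,\cG\in\sE$. A homogeneous basis of $\HH(\cG)$ identifies $l_*\cG$ with a sum of shifts of the constant sheaf on $B\Iw$, since cohomology is conservative there. Hence \eqref{eq:kunneth} is bijective.

We check that it respects the decompositions. Let $a\in\HH(\cF)$ and $b\in\HH(\cG)$ lie in the components $u$ and $v$. The stalks of $\cF$ and $\cG$ have free cohomology, so $a$ and $b$ restrict to zero at all other fixed points. The convolution space $LG\times^{\Iw}\Fl$ is equivariantly isomorphic to $\Fl\times\Fl$. Its fixed points are the pairs $(u',v')$, and the exterior product of $a$ and $b$ vanishes at all of them except possibly $(u,v)$. The stalk of $\cF\star\cG$ at $w$ is the cohomology of the fibre of the multiplication map over $w$. The fixed points of this fibre are the pairs with $u'v'=w$. Applying Lemma~\ref{lem:loc} to the fibre shows that the image of $a\otimes b$ has no component at $w\neq uv$.

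\emph{Generators.} Clearly $\HH(\delta_x)=R_x$. By \S\ref{ss:loop}(3),
\[
\HH(\cB_s)=H^*(B\Iw\times_{BP_s}B\Iw)=R\otimes_{R^s}R,
\]
and restriction to the two fixed points gives the decomposition of $B_s$. Thus $\HH$ takes values in $\SB$.

\emph{Full faithfulness.} Monoidal functors preserve duals. By Lemma~\ref{lem:even}(1), it suffices to show that $\Hom(\delta_e,\cE)\to\Hom(R_e,\HH(\cE))$ is bijective for $\cE\in\sE$. Evaluation at $1$ identifies the target with the elements of degree zero in $\HH(\cE)\cap\HH(\cE)^e$. Let $U$ be the complement of $e$ in the support of $\cE$. By evenness there is an exact sequence
\[
0\to H^*_{\sS}(j_e^!\cE)\to\HH(\cE)\to H^*_{\sS}(U,\cE)\to0 .
\]
The last term is free. By Lemma~\ref{lem:loc}, it therefore embeds in $\bigoplus_{w\neq e}\HH(\cE)^w$. So the first term is exactly $\HH(\cE)\cap\HH(\cE)^e$. Its degree zero part is $\Hom(\delta_e,\cE)$, as desired. Essential surjectivity now follows because $h\sE$ is idempotent complete.

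\emph{Compatibilities.} The functor $\HH$ and the maps \eqref{eq:kunneth} commute with tensoring by even complexes of vector spaces. There is a canonical identification of vector spaces $\HH(\Fr_*\cF)=\HH(\cF)$, which is compatible with \eqref{eq:kunneth} because $\Fr$ is an automorphism of the groupoid $\Hk$. It twists the actions of $R$ by \eqref{eq:frobR}, and it moves the stalk at $w$ to the stalk at $\sigma(w)$. So it is a monoidal isomorphism $\HH\varphi\cong\tau\HH$.
\end{proof}

\section{Frobenius and formality}\label{sec:formal}

Theorem~\ref{thm:bim} concerns a homotopy category. To take traces we need the monoidal $\infty$-category and its automorphism. We now show that these carry no further information.

\begin{defn}
A \emph{realization} of $(\mathbf W,q)$ consists of the following.
\begin{enumerate}
\item A small, idempotent complete, stable monoidal $\infty$-category $\sA$ with a monoidal automorphism $\varphi$.
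\item A full monoidal subcategory $\sE\subset\sA$ that generates $\sA$ and is stable under $\varphi$, even shifts, finite sums and summands. We require that there be no odd $\Ext$ groups between its objects.
\item An equivalence $\HH\colon h\sE\isoto\SB(\mathbf W)$ of $\Vev$-algebras that intertwines $\varphi$ with $\tau$.
\end{enumerate}
\end{defn}

\begin{thrm}\label{thm:rigid}
Any two realizations of $(\mathbf W,q)$ are related by a $\varphi$-equivariant monoidal equivalence that induces the identity of $\SB(\mathbf W)$.
\end{thrm}

The proof occupies the next two subsections.

\subsection{Pure objects}
Let $m$ be the order of $\sigma$. We may view an isomorphism $\theta\colon\tau M\to M$ as a linear automorphism of $M$. Call the pair $(M,\theta)$ \emph{pure} if $(q^n\theta)^m=1$ on the part of degree $2n$, for every $n$. Let $\sP$ be the category of pure pairs with $M\in\SB$, whose morphisms are those commuting with $\theta$. It is additive and monoidal, with unit $(R,\tau)$.

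Define $\sP_0$ in the same way from evenly graded vector spaces with an automorphism. It is a semisimple symmetric monoidal category, and $\sP$ is an algebra over it. Its simple objects are invertible. They are
\[
L_{n,\zeta}=(\Lambda[2n],\ \zeta^{-1}q^n),\qquad n\in\Z,\quad \zeta^m=1 .
\]

\begin{lem}\label{lem:pure}
\begin{enumerate}
\item Every object of $\SB$ is a summand of a bimodule that underlies a pure pair.
\item For pure pairs $M$ and $N$, we have
\[
\Hom_{\SB}(M,N[2n])=\bigoplus_{\zeta^m=1}\Hom_{\sP}(M,L_{n,\zeta}\otimes N).
\]
The summand $\zeta$ is the $\zeta q^{-n}$-eigenspace of $u\mapsto\theta_Nu\theta_M^{-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), it suffices to consider $R_x\otimes B_{s_1}\otimes\dots\otimes B_{s_j}$. Applying $\tau$ to each tensor factor $R$ maps it to the bimodule indexed by $\sigma(x),\sigma(s_1),\dots,\sigma(s_j)$. The sum of the $m$ translates is then a pure pair. For (2), purity shows that the $m$-th power of $u\mapsto\theta_Nu\theta_M^{-1}$ is $q^{-nm}$ on maps of degree $2n$.
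\end{proof}

Fix a realization $\sA$. The automorphism $\varphi$ is an action of $\Z$. Its $\infty$-category of homotopy fixed points $\sA^\varphi$ is an algebra over $\Perf(\Lambda)^{B\Z}$, the category of perfect complexes with an automorphism. Let $\sP_\sA\subset\sA^\varphi$ be the full monoidal subcategory of objects that lie over $\sE$ and whose image under $\HH$ is pure.

\begin{lem}\label{lem:discrete}
The $\infty$-category $\sP_\sA$ has discrete mapping spaces. Likewise, $\sP_0$ is a full symmetric monoidal subcategory of $\Perf(\Lambda)^{B\Z}$. The functor $\HH$ gives an equivalence $\sP_\sA\simeq\sP$ of $\sP_0$-algebras.
\end{lem}

\begin{proof}
Let $x,y\in\sP_\sA$, and let $\Phi$ be the induced automorphism of $\mathrm R\!\Hom_\sA(x,y)$. The mapping spectrum in $\sA^\varphi$ is the fibre of $\Phi-1$. The odd $\Ext$ groups vanish. By Lemma~\ref{lem:pure}(2), the operator $\Phi-1$ is invertible on $\Ext^{2n}$ for $n\neq0$. So the fibre has cohomology only in degrees $0$ and $1$, and its $H^0$ is $\Hom(x,y)^\Phi$. The mapping space is therefore the set $\Hom(x,y)^\Phi$. The same computation applies to $\sP_0$.

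It follows that $\sP_\sA\to(h\sE)^\varphi\simeq\SB^\tau$ is fully faithful. Its image is $\sP$, since an isomorphism $\varphi x\to x$ in $h\sE$ lifts to $\sE$. Passage to homotopy categories and to fixed points respects products. So this functor is a morphism of $\sP_0$-algebras.
\end{proof}

\subsection{Reconstruction}
For a small additive category $\mathsf Q$, let $\sD(\mathsf Q)$ be the $\infty$-category of additive functors from $\mathsf Q^{\mathrm{op}}$ to spectra. It is the presentable stable category freely generated by $\mathsf Q$ as an additive category. The objects of $\mathsf Q$ are compact generators, and the mapping spectra between them are the groups $\Hom_{\mathsf Q}$, placed in degree zero. Day convolution extends monoidal and module structures from $\mathsf Q$ to $\sD(\mathsf Q)$; see \cite[\S4.8.1]{HA}. We write $\Sigma$ for the suspension in these categories, and $\sD(\Lambda)$ for the derived category of vector spaces.

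The forgetful functors $\sP_0\to\Perf(\Lambda)$ and $\sP\simeq\sP_\sA\to\sA$ factor through homotopy fixed points. They are thus $\Z$-equivariant for the trivial action on their sources. The first gives an equivariant symmetric monoidal functor $\upsilon\colon\sD(\sP_0)\to\sD(\Lambda)$, which does not depend on $\sA$. Together they give an equivariant monoidal functor
\begin{equation}\label{eq:reconstruct}
\sD(\sP)\otimes_{\sD(\sP_0)}\sD(\Lambda)\longrightarrow\Ind\sA .
\end{equation}
The action of $\Z$ on the source comes from the equivariant structure of $\upsilon$. The source, with this action, depends only on $(\mathbf W,q)$.

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
We show that \eqref{eq:reconstruct} is an equivalence. The category $\sD(\sP_0)$ is a product of copies of $\sD(\Lambda)$, indexed by the invertible compact objects $L_{n,\zeta}$. Hence the right adjoint $\upsilon^R$ is continuous and $\sD(\sP_0)$-linear. Since $\upsilon(L_{n,\zeta})=\Lambda[2n]$, we have
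\[
\upsilon^R(\Lambda)=\bigoplus_{n,\zeta}\Sigma^{-2n}L_{n,\zeta}.
\]
The adjunction survives tensoring with $\sD(\sP)$. So the objects $x\otimes\Lambda$, for $x\in\sP$, are compact generators of the source of \eqref{eq:reconstruct}, and
\begin{align*}
\mathrm R\!\Hom(x\otimes\Lambda,y\otimes\Lambda)
&=\mathrm R\!\Hom_{\sD(\sP)}(x,\upsilon^R(\Lambda)\otimes y)\\
&=\bigoplus_{n,\zeta}\Sigma^{-2n}\Hom_{\sP}(x,L_{n,\zeta}\otimes y).
\end{align*}
The counit $\upsilon\upsilon^R(\Lambda)\to\Lambda$ is the identity on each summand. Therefore \eqref{eq:reconstruct} maps the summand $(n,\zeta)$ identically onto the $\zeta q^{-n}$-eigenspace in $\Ext^{2n}_\sA(x,y)$. By Lemma~\ref{lem:pure}(2) and the vanishing of odd $\Ext$ groups, the functor is fully faithful on compact generators. By Lemma~\ref{lem:pure}(1), it sends them to compact generators. So it is an equivalence.

Apply this to two realizations and pass to compact objects. The resulting equivalence commutes with $\HH$ on the objects underlying pure pairs. It does so on all morphisms between them, because these are sums of the eigenvectors above. Taking summands gives the last assertion.
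\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
By Lemma~\ref{lem:even} and Theorem~\ref{thm:bim}, both Hecke categories are realizations of the same datum. The equivalence of Theorem~\ref{thm:rigid} matches the objects $\delta_x$ and $\cB_s$. The space $\Hom(\cB_s,\delta_e)$ is a line, and the cone of a nonzero element is $\Delta_s$. So the equivalence matches the objects $\Delta_s$. Taking products and inverses, it matches all $\Delta_w$ and $\nabla_w$.
\end{proof}

\section{The coherent realization}\label{sec:coherent}

\subsection{The group $\check G^I$ and inner twists}\label{ss:dual}
Put $\check H=\check G^I$, with Lie algebra $\fh$, and put $C=Z(\check G)^I$. We recall the following from \cite[Proposition 4.1]{Hai1} and \cite[\S5]{Hai2}. The identity component $\check H^\circ$ is reductive and has a pinning preserved by $\sigma$. We have $\check H=C\check H^\circ$ and $X^*(\check T^I)=X$. The Weyl group of $\check H^\circ$ is the finite Weyl group $W_0$ of $G_{\breve F}$, and its simple roots are the images in $X$ of the simple coroots of $G$. The group $\check G_{\mathrm{sc}}^I$ is connected. In particular, \eqref{eq:cover} is exact.

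Let $G^*$ be the quasi-split inner form of $G$, with Frobenius $\sigma^*$. For $G^*$ we choose the Borel subgroup and the special vertex of \S\ref{ss:loop} to be $\sigma^*$-stable. Then
\begin{equation}\label{eq:W}
W=X\rtimes W_0,\qquad\Waff=Q\rtimes W_0,
\end{equation}
compatibly with $\sigma^*$, where $Q\subset X$ is the root lattice of $\check H$. The set $\mathbb S$ is determined by the action of $\Waff$ on $X_{\mathbb R}$ and by the dominant chamber. So the Weyl datum of $G^*$ can be read off from the pinned group $\check H$ and its automorphism $\sigma$.

Let $W_{\mathrm{ad}}$ be the Iwahori--Weyl group of the adjoint group. Its subgroup of length zero elements is $\Omega_{\mathrm{ad}}=X^*(Z(\check G_{\mathrm{sc}})^I)$. By \cite{Kot}, every class in $H^1(F,G^*_{\mathrm{ad}})$ is represented by a lift $\dot\omega\in G^*_{\mathrm{ad}}(\breve F)$ of an element $\omega\in\Omega_{\mathrm{ad}}$. We may therefore identify $G_{\breve F}$ with $G^*_{\breve F}$ so that the Frobenius of $G$ is $\Ad(\dot\omega)\sigma^*$. This Frobenius preserves $S$ and the alcove, and we use them for $G$. This defines the character $\omega$ of the introduction. If $G$ is quasi-split, we take $\dot\omega=1$.

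\subsection{The Steinberg stack}\label{ss:steinberg}
Let $M$ be a pinned reductive group over $\Lambda$ that is generated by its identity component and its centre. Suppose that it has a pinned automorphism $\sigma$ of finite order. Let $B_M$ be the product of the centre and the negative Borel subgroup, and let $\fn$ be the Lie algebra of its unipotent radical. Put
\[
\sX_M=\fn/B_M,\qquad\sY_M=\operatorname{Lie}(M)/M,\qquad\St_M=\sX_M\times_{\sY_M}\sX_M ,
\]
where the fibre product is derived. The category $\Coh(\St_M)$ of bounded coherent complexes is monoidal under convolution $*$, with unit $\cO_\Delta=\Delta_*\cO_{\sX_M}$. A character $\lambda$ of $B_M$ gives an object $\cO_\Delta(\lambda)$. Let $f$ be the automorphism of all these stacks given by $\sigma$ on groups and by $q^{-1}\sigma$ on Lie algebras.

\begin{thrm}[Bezrukavnikov, Zhu]\label{thm:unram}
Let $G'$ be an unramified group over $\mathbb F_q(\!(t)\!)$. There is an equivalence of monoidal $\infty$-categories $\sH_{G'}\simeq\Coh(\St_{\check G'})$ that intertwines $\varphi$ with $f_*$ and sends $J_\lambda$ to $\cO_\Delta(\lambda)$.
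\end{thrm}

This is the theorem of \cite{Bez}, in the $\infty$-categorical and Frobenius equivariant form of \cite[\S5.1]{Zhu}. The latter reference uses unipotent elements, $!$-convolution and the $C$-group. One passes to our conventions by the exponential map, a twist by the dualizing complex of $\sX_{\check G'}$, and a choice of $\sqrt q$.

\subsection{An unramified envelope}\label{ss:envelope}
Choose $n\geq1$ that kills $\pi_0(C)$, so that $C=C^\circ\cdot C[n]$. The connected pinned group $\check G'=\check G^I_{\mathrm{sc}}\times C^\circ$, with its automorphism $\sigma$, is the dual of an unramified group $G'$ over $\mathbb F_q(\!(t)\!)$. Put
\[
M=\check G'\times C[n],\qquad A=X^*(C[n]).
\]
Multiplication is a $\sigma$-equivariant surjection $M\to\check H$ with finite central kernel $K$. Let $W'$ be the Iwahori--Weyl group of $G'$, and set
\[
W_1=W'\times A=W_{\mathrm{ad}}\times X^*(C^\circ\times C[n]).
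\]
We regard $A$ as consisting of translations of length zero. The translation group $X_1$ of $W_1$ is the character group of $B_M$, and $W_1/\Waff=X^*(Z(M))$. Restriction to $K$ gives a homomorphism $c\colon W_1\to X^*(K)$.

\begin{lem}\label{lem:datum}
The Weyl datum of $G$ is isomorphic to the datum given by $\ker c\subset W_1$, with the automorphism $\Ad(\omega)\sigma^*$.
\end{lem}

\begin{proof}
The isogeny $M\to\check H$ identifies $X$ with the subgroup of $X_1$ that is trivial on $K$. It matches root lattices, Weyl groups and dominant chambers. By \eqref{eq:W}, it identifies $W$ with $\ker c$, compatibly with $\mathbb S$, with length and with $\sigma^*$.

The resulting embedding $W\to W_1$ factors through $W_{\mathrm{ad}}\times\Omega$, where $\Omega=X^*(C)$. The element $\dot\omega$ acts on $W_{\mathrm{ad}}$ by conjugation by $\omega$, and acts trivially on $\Omega$. So it acts on $W$ by conjugation by $\omega\in W_1$.
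\end{proof}

Since $X$ has finite index in $X_1$, the data of $W$, $W'$ and $W_1$ have the same representation $\fa$. Put
\[
\sH_1=\sH_{G'}\otimes\Perf(BC[n])=\bigoplus_{a\in A}\sH_{G'} .
\]
This is a monoidal category with an automorphism $\varphi_1$, given by $\varphi$ and by the action of $\sigma$ on $A$. Its standard objects are indexed by $W_1$. By Theorem~\ref{thm:bim}, it is a realization of the datum of $W_1$ with the automorphism $\sigma^*$. It decomposes as $\bigoplus_{\chi\in X^*(K)}\sH_1^\chi$, where $\sH_1^\chi$ is generated by the $\Delta_w$ with $c(w)=\chi$. We write $\sH_1^0$ for the summand of the trivial character.

\begin{prop}\label{prop:envelope}
There is a monoidal equivalence $\sH_G\simeq\sH_1^0$ that matches standard and costandard objects and intertwines $\varphi$ with
\[
\psi=\delta_\omega\star\varphi_1(-)\star\delta_\omega^{-1}.
\]
\end{prop}

\begin{proof}
The even objects of $\sH^0_1$ correspond to the bimodules generated by the $B_s$ and the $R_x$ with $x\in\Omega$. Consider the functor $N\mapsto R_\omega\otimes_RN\otimes_RR_{\omega^{-1}}$. It twists both actions of $R$ by $\omega^{-1}$, and it conjugates the labels by $\omega$. So $\HH$ intertwines $\psi$, as a monoidal functor, with the functor $\tau$ attached to $\Ad(\omega)\sigma^*$. By Lemma~\ref{lem:datum}, the pair $(\sH_1^0,\psi)$ is a realization of the Weyl datum of $G$. Now apply Theorem~\ref{thm:rigid}, and argue as in the proof of Theorem~\ref{thm:transfer}.
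\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bez}]
We have $\St_M=\St_{\check G'}\times BC[n]$. So Theorem~\ref{thm:unram} gives a monoidal equivalence
\[
\BB_1\colon\sH_1\isoto\Coh(\St_M)
\]
that intertwines $\varphi_1$ with $f_*$ and sends $J_\lambda$ to $\cO_\Delta(\lambda)$, for $\lambda\in X_1$.

The target is the direct sum of the subcategories $\Coh(\St_M)_\chi$ on which $K$ acts by $\chi$, and convolution multiplies these characters. The object $\cB_s$ is indecomposable and has a nonzero map to the unit, so $K$ acts trivially on $\BB_1(\cB_s)$. Products of the $\cB_s$ generate the sheaves on the neutral component. Every other component is obtained from this one by convolution with some $J_\lambda$. It follows that
\begin{equation}\label{eq:graded}
\BB_1(\sH_1^\chi)=\Coh(\St_M)_\chi .
\end{equation}

The morphism $\sY_M\to\sY_{\check H}$ is a $K$-gerbe, and $\sX_M$ is the base change of $\sX_{\check H}$ along it. Hence pullback identifies $\Coh(\St_{\check H})$, monoidally and $f_*$-equivariantly, with the summand of $\Coh(\St_M)$ on which $K$ acts trivially. Let $\BB_G$ be the composite of the equivalence of Proposition~\ref{prop:envelope} with $\BB_1$. It has the required effect on Wakimoto sheaves, since these are products of standard and costandard objects. If $G$ is quasi-split, then $\psi=\varphi_1$.
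\end{proof}

\section{The central functor}\label{sec:central}

We use two properties of the nearby cycles $\Zent(V)$. First, $\Zent(V)\star\cF\cong\cF\star\Zent(V)$ for all $\cF\in\sH_G$. Second, $\Zent(V)$ has a finite filtration by Wakimoto sheaves, in which the multiplicity of $J_\lambda$ is the dimension of the $\lambda$-weight space of $V|_{\check T^I}$. See \cite[\S\S2--3]{Cil} in equal characteristic and \cite[Theorem 1.1 and \S4]{ALWY} in mixed characteristic. No tameness is needed for these statements. We show that they determine $\Zent(V)$.

\begin{prop}\label{prop:classify}
Let $\mathcal Z\in\Coh(\St_{\check H})$ be an iterated extension of objects $\cO_\Delta(\lambda)$, with multiplicities $m_\lambda$. Suppose that $\mathcal Z*\cF\cong\cF*\mathcal Z$ for all $\cF$. Then $\mathcal Z\cong U\otimes\cO_\Delta$, where $U$ is a representation of $\check H$ with character $\sum m_\lambda e^\lambda$.
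\end{prop}

\begin{proof}
Write $B=B_{\check H}$. Let $\mathscr B=\check H/B$ be the flag variety and $\widetilde{\mathcal N}=\check H\times^B\fn$ the Springer resolution.

\emph{Step 1: $\mathcal Z$ comes from a vector bundle on the diagonal.} The object $\mathcal Z$ lies in the heart, so it is an equivariant coherent sheaf on the classical fibre product $\widetilde{\mathcal N}\times_{\fh}\widetilde{\mathcal N}$. Let $\mathcal J$ be the ideal of the diagonal. Over the open set of regular elements of $\fh$, the Springer map is a closed immersion, so $\mathcal J$ vanishes there. Thus $\mathcal J\mathcal Z$ is supported on a proper closed subset of the diagonal. An iterated extension of line bundles on the diagonal has no nonzero subsheaf with such support. Hence $\mathcal J\mathcal Z=0$. So $\mathcal Z=\Delta_*\cV$, where $\cV$ is an iterated extension of the line bundles $\cO(\lambda)$ on $\widetilde{\mathcal N}$.

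\emph{Step 2: $\cV$ is trivial on the zero section.} Take $\cF$ to be the structure sheaf of the fibre $\mathscr B\times\mathscr B$ over $0$. The hypothesis gives $\cV|_{\mathscr B}\boxtimes\cO\cong\cO\boxtimes\cV|_{\mathscr B}$. Restricting to $\mathscr B\times\{\mathrm{pt}\}$ shows that $\cV|_{\mathscr B}$ is a trivial vector bundle. Equivariantly, it is therefore $U\otimes\cO_{\mathscr B}$, with $U=H^0(\mathscr B,\cV|_{\mathscr B})$. Its fibre at the base point shows that $U$ has the stated character.

\emph{Step 3: the trivialization extends.} The bundle $\cV$ corresponds to a $B$-equivariant finite projective $\cO(\fn)$-module $P$. If $\fm$ is the ideal of the origin, then $P/\fm P=U$. We claim that
\begin{equation}\label{eq:vanish}
H^1(B,U^*\otimes\fm^iP)=0\qquad\text{for all }i\geq0 .
\end{equation}
This cohomology is computed by the $\check T^I$-invariants of the complex $\bigwedge^\bullet\fn^*\otimes U^*\otimes\fm^iP$. For large $i$ there are no such invariants, because all weights have positive height. Next, $\fm^iP/\fm^{i+1}P=\Sym^i\fn^*\otimes U$, and
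\[
\bigoplus_iH^1(B,U^*\otimes U\otimes\Sym^i\fn^*)=\bigl(U^*\otimes U\otimes H^1(\widetilde{\mathcal N},\cO)\bigr)^{\check H}=0
\]
by \cite{Hes}. Descending induction on $i$ proves \eqref{eq:vanish}.

The case $i=1$ shows that the identity of $U$ lifts to a $B$-map $U\to P$. The induced map $U\otimes\cO(\fn)\to P$ is an isomorphism at the origin. Its degeneracy locus is closed and stable under $\check T^I$, which contracts $\fn$ to the origin. So this locus is empty, and $\cV\cong U\otimes\cO$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:central}]
Define $\Zent^I(U)=\BB_G^{-1}(U\otimes\cO_\Delta)$. This functor is monoidal. A filtration of $U$ by $B_{\check H}$-submodules with one dimensional quotients exhibits $\Zent^I(U)$ as an iterated extension of Wakimoto sheaves. Hence it is perverse.

Apply Proposition~\ref{prop:classify} to $\BB_G\Zent(V)$. Since $\check H=C\check H^\circ$, a representation of $\check H$ is determined by its restriction to $\check T^I$. So $\Zent(V)\cong\Zent^I(\Res V)$. The category $\Rep(\check G)$ is semisimple and both functors are $\Lambda$-linear. Choosing such an isomorphism for each irreducible $V$ therefore gives an isomorphism of functors.
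\end{proof}

\section{Proof of the correspondence}\label{sec:proof}

Let $\cC$ be a presentable monoidal category and $\mathcal M$ a $\cC$-bimodule. Put $\Tr(\cC,\mathcal M)=\cC\otimes_{\cC\otimes\cC^{\mathrm{rev}}}\mathcal M$. For a monoidal automorphism $\varphi$, let $\mathcal M_\varphi$ denote $\mathcal M$ with its right action precomposed with $\varphi$. We write $\Tr(\cC,\varphi)$ for $\Tr(\cC,\cC_\varphi)$.

\subsection{The constructible trace}
The functor $\Ch$ is pull-push along the correspondence
\[
\Hk\longleftarrow LG/\Ad_\sigma\Iw\longrightarrow\Isoc_G .
\]
By Lang's theorem, $\Ch(\delta_e)=i_{1*}\cInd_{\cI(O_F)}^{G(F)}\Lambda$.

\begin{thrm}[Zhu]\label{thm:zhu}
The functor $\Ch$ induces an equivalence
\[
\Tr(\Ind\sH_G,\varphi)\isoto\Shvu(\Isoc_G).
\]
\end{thrm}

This is \cite[Theorem 4.125]{Zhu}; see also Remark 4.126 there. With our coefficients, the finitely generated sheaves of that paper on $\Isoc_G$ are exactly the compact ones. As we apply the theorem to every $G$, we recall its proof far enough to show that ramification and quasi-splitness play no part in it.

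Full faithfulness is a case of \cite[Propositions 8.57 and 8.71]{Zhu}, which concern arbitrary convolution diagrams. For $B\Iw\to BLG$, the inputs are that $\Iw$ is pro-smooth, that $\Fl$ is ind-proper, and the K\"unneth formula for ind-constructible sheaves on powers of $\Hk$. The last holds because these categories are generated by exterior products of standard objects.

The image is generated by the objects $\Ch(\nabla_w)$. Deligne--Lusztig reduction and \cite{HN} allow one to take $w=ux$ of the following form. The element $x$ is $\sigma$-straight and minimal in $W_Jx$, the subset $J\subset\mathbb S$ is stable under $\Ad(x)\sigma$, the group $W_J$ is finite, and $u\in W_J$. The pair $(x,J)$ determines $b\in B(G)$ and a parahoric subgroup $P\subset G_b(F)$, and every such $(b,P)$ arises up to conjugacy. Up to shift, $\Ch(\nabla_{ux})$ is then $i_{b*}\cInd_P^{G_b(F)}$ of the homology of the Deligne--Lusztig variety of $u$; see \cite[\S4]{He} and \cite[\S4]{Zhu}. As $u$ varies, the constituents of this homology are the unipotent representations of the reductive quotient of $P$. So the image is generated by the objects $i_{b*}\pi$ with $\pi$ unipotent. By \cite[Theorem 1.2]{Zhu}, they generate $\Shvu(\Isoc_G)$. The geometric input here is the Iwahori--Bruhat decomposition and Lang's theorem, which hold for all $G$.

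\subsection{The coherent trace}
Let $\mu\colon\sX\to\sY$ be a proper morphism of smooth quotient stacks over $\Lambda$, with compatible automorphisms $f$. Let $\sY^f$ be the derived stack of fixed points, and consider the correspondence
\[
\sX\times_\sY\sX\xleftarrow{\ d\ }\sX\times_\sY\sY^f\xrightarrow{\ \pi\ }\sY^f ,
\]
where $d$ sends a point over $x\in\sX$ to $(x,f(x))$. A point of the stack of singularities of $\sY^f$ is a fixed point $y$ together with an $f$-invariant covector $\xi\in H^0(T_y^*\sY)$.

\begin{thrm}[Ben-Zvi--Nadler--Preygel, Ben-Zvi--Chen--Helm--Nadler]\label{thm:bnp}
The functor $\pi_*d^*$ induces a fully faithful functor
\[
\Tr(\IndCoh(\sX\times_\sY\sX),f_*)\to\IndCoh(\sY^f).
\]
Its image consists of the sheaves with singular support in the set of $(y,\xi)$ such that $\xi$ pulls back to zero at some point of $\mu^{-1}(y)$.
\end{thrm}

The case where $f$ is trivial and $\mu$ is surjective is \cite[Theorem 1.2.12]{BNP}. For the form stated here see \cite[\S3]{BCHN}. The functor is obtained from the cyclic bar complex by pull-push along correspondences over $\sY$. In particular it is $\QCoh(\sY)$-linear, where $\QCoh(\sY)$ acts on the trace through the coefficient bimodule.

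\begin{lem}\label{lem:trace}
For $\sX_{\check H}\to\sY_{\check H}$, Theorem~\ref{thm:bnp} gives an equivalence
\[
\Tr(\IndCoh(\St_{\check H}),f_*)\isoto\IndCoh(\Loc_G).
\]
\end{lem}

\begin{proof}
The stack $\sY_{\check H}^f$ is the quotient by $\check H$ of the derived zero locus of
\[
\check H\times\fh\to\fh,\qquad(g,N)\mapsto q^{-1}\Ad(g)\sigma(N)-N .
\]
Suppose that $\eta\in\fh$ satisfies $\Ad(g)\sigma(\eta)=q^{\pm1}\eta$. As $\sigma$ has finite order, $\eta$ is conjugate to $q^j\eta$ for some $j\neq0$. So all invariant polynomials of positive degree vanish on $\eta$, and $\eta$ is nilpotent. In particular, $N$ is nilpotent at each point of $\cL$.

There are finitely many nilpotent orbits, and each nonempty fibre of $(g,N)\mapsto N$ is a coset of a centralizer. Thus $\dim\cL\leq\dim\check H$. The zero locus is therefore a classical complete intersection, and $\sY^f_{\check H}=\Loc_G$.

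Identify $\fh^*$ with $\fh$ by a nondegenerate form that is invariant under $\check H$ and $\sigma$. A singular covector at $(g,N)$ is an element $\xi$ with $[N,\xi]=0$ and $\Ad(g)\sigma(\xi)=q^{-1}\xi$. By the first paragraph, $\xi$ is nilpotent. Two commuting nilpotent elements lie in the nilradical of a common Borel subalgebra. This subalgebra gives a point of $\sX_{\check H}$ over $N$. The covector $\xi$ pulls back to zero there, because the nilradical is isotropic. So the singular support condition holds for every sheaf.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We keep the notation of \S\ref{ss:envelope}. Put $\chi=c(\omega)$ and $\cC=\IndCoh(\St_{\check H})$. By Theorem~\ref{thm:zhu} and Proposition~\ref{prop:envelope},
\[
\Shvu(\Isoc_G)\simeq\Tr(\Ind\sH_1^0,\psi).
\]
Right convolution with $\delta_\omega$ is an equivalence of bimodules $(\sH_1^0)_\psi\simeq(\sH_1^\chi)_{\varphi_1}$, since $\psi(\cF)\star\delta_\omega=\delta_\omega\star\varphi_1(\cF)$. By \eqref{eq:graded}, we obtain
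\begin{equation}\label{eq:twistedtrace}
\Shvu(\Isoc_G)\simeq\Tr\bigl(\cC,(\IndCoh(\St_M)_\chi)_{f_*}\bigr).
\end{equation}

For a derived scheme $Y$ of finite type with an action of $\check H$, de-equivariantization \cite{Gai} gives
\[
\IndCoh(Y/M)_\chi\simeq\IndCoh(Y/\check H)\otimes_{\QCoh(B\check H)}\QCoh(BM)_\chi .
\]
For the Steinberg variety this is an equivalence of $\cC$-bimodules, because convolution is linear over $\QCoh(B\check H)$. The trace commutes with this tensor product in the coefficient bimodule. By Lemma~\ref{lem:trace} and the linearity in Theorem~\ref{thm:bnp}, the right side of \eqref{eq:twistedtrace} is
\[
\IndCoh(\cL/\check H)\otimes_{\QCoh(B\check H)}\QCoh(BM)_\chi\simeq\IndCoh(\cL/M)_\chi .
\]
The map $M\to\check H$ factors through a surjection $M\to\widetilde H$, and $\chi$ is the pullback of the character $\omega$ of the kernel in \eqref{eq:cover}. Hence $\IndCoh(\cL/M)_\chi=\IndCoh(\Loc_G)_\omega$. This defines the equivalence $\LL_G$.

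By construction,
\begin{equation}\label{eq:formula}
\LL_G\Ch(\cF)\cong\pi_*d^*\bigl(\BB_G(\cF)*\BB_1(\delta_\omega)\bigr),
\end{equation}
where $\pi$ and $d$ are base changed from $B\check H$ to $BM$. By Theorem~\ref{thm:central}, $\BB_G\Zent(V)\cong V\otimes\cO_\Delta$. So (1) follows from \eqref{eq:formula} and the projection formula.

If $G$ is quasi-split, then \eqref{eq:formula} gives $\LL_G\Ch(\delta_e)\cong\pi_*d^*\cO_\Delta$. By base change, this is the direct image of the structure sheaf along $\sX_{\check H}^f\to\sY_{\check H}^f$. This is the coherent Springer sheaf, which proves (2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:embed}]
The functors $i_{b*}$ are fully faithful by \cite[Theorem 1.2]{Zhu}, and they carry unipotent representations into $\Shvu(\Isoc_G)$. Compose them with $\LL_G$. The representation $\cInd_{\cI(O_F)}^{G(F)}\Lambda$ is projective, and its endomorphism ring is the Iwahori--Hecke algebra. The second assertion now follows from Theorem~\ref{thm:main}(2).
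\end{proof}

\end{document}
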